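\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=1.0in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ten}{\otimes}
\newcommand{\eps}{\varepsilon}
\newcommand{\lm}{\lambda}
\newcommand{\Lm}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\mc}[1]{\mathcal{#1}}

\begin{document}

\title{An uncertainty principle for learning with quantum memory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that learning an $n$-bit parity from a stream of polynomially many random
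equations requires $\Omega(n^2)$ qubits of memory. This matches Gaussian elimination
and improves the linear bound on quantum memory of Liu, Raz and Zhan. More generally,
$n^r$ samples force $\Omega(n^2/r)$ qubits, for $r$ up to a constant multiple of
$\sqrt{n/\log n}$. The proof rests on an uncertainty principle for operator-valued
functions, in which a trace inequality of Golden--Thompson type reduces a R\'enyi
divergence to an overlap controlled by Plancherel's theorem. We also treat noisy
equations and general learning problems with a spectral bound, and we show that Raz's
bounded-storage encryption scheme resists quantum memory of quadratic size.
\end{abstract}

\maketitle

\section{Introduction}

In the parity learning problem, a secret $x\in\F_2^n$ is to be recovered from a stream of
random equations $(a,a\cdot x)$, each of which is seen once. Gaussian elimination does
this with $O(n)$ samples and $O(n^2)$ bits of memory. Steinhardt, Valiant and Wager
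\cite{SVW} conjectured that no efficient learner can use much less memory. This was
confirmed by Raz \cite{Raz1}, who showed that a classical learner with $S$ bits of memory
and $T$ samples must satisfy
\begin{equation}\label{raz}
S\geq cn^2\qquad\text{or}\qquad T\geq 2^{cn}
\end{equation}
for an absolute constant $c>0$. The result was later extended to large classes of
learning problems \cite{Raz2,GRT} and to noisy equations \cite{GKLR}.

Quantum memory can be exponentially more powerful than classical memory in one-pass
computation \cite{GKKRW}, so (\ref{raz}) says little about a learner who stores qubits.
Liu, Raz and Zhan \cite{LRZ} proved that a learner with $cn^2$ classical bits and $cn$
qubits still needs exponentially many samples. Their bound on the number of qubits is
linear, and they left open whether quadratically many qubits are needed. To the best of
our knowledge, it has not been ruled out that polynomially many samples and $O(n)$ qubits
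suffice.

In this paper we settle the question for learners with polynomially many samples. We show
that a learner with $S$ qubits of memory who finds $x$ with probability greater than
$2^{-n/6}$ must satisfy
\begin{equation}\label{main}
S\geq \frac{cn^2}{r}\qquad\text{or}\qquad T\geq n^{r},
\qquad\text{for every }\ 1\leq r\leq c\sqrt{n/\log n}.
\end{equation}
For fixed $r$ this is optimal up to the constant. It also shows that $n^{2-\kappa}$
qubits, with $0<\kappa<1/2$, force $2^{\Omega(n^\kappa\log n)}$ samples. We obtain
similar bounds for noisy equations and for distinguishing the equations from random
noise. We do not obtain the full quantum analog of (\ref{raz}), with exponentially many
samples at quadratic memory. In particular, (\ref{main}) does not contain the theorem of
\cite{LRZ}.

Part of our argument parallels the method by which Frank and Lieb \cite{FL}, and then Crann and
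Kalantar \cite{CK} for quantum groups, proved entropic uncertainty principles. There, the
Gibbs variational principle converts an entropy into a trace, the Golden--Thompson
inequality bounds this trace by the overlap of two operators, and the overlap is computed
from the unitarity of the Fourier transform. We carry out three analogous steps at a
finite exponent $k$ of order $n$, with H\"older's inequality and the Lieb--Thirring
inequality as the first two. The outcome is that one more sample barely changes a certain
R\'enyi divergence, provided that the memory is spread out as a function of $x$.

The use of a high moment as a measure of progress comes from Raz \cite{Raz2}, as does the
idea of discarding the rare event on which the memory is not spread out. Classically,
discarding an event can only lower the moment. For quantum memory the corresponding
projection can raise it, and this is the main obstacle. We pay a polynomial factor for
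each projection, and we arrange by an induction on the time scale that only few
projections are needed.

We now fix the model. Logarithms are to base $2$, and Hilbert spaces are
finite-dimensional. Let $X$ be a finite set and let $(Z,P)$ be a finite probability space
with $P>0$. We write $\E_x$ for the uniform average over $X$, and $\E_z$ for the average
with respect to $P$. A \emph{learning problem of order $n$ and bias} $\eps\in(0,1]$ is a
family of functions $h_x:Z\to[-1,1]$, $x\in X$, such that $\E_zh_x(z)=0$ and
\begin{equation}\label{bessel}
\E_z\big|\E_x\,c_xh_x(z)\big|^2\leq 2^{-n}\,\E_x|c_x|^2\qquad(c\in\C^X).
\end{equation}
The secret $x$ is uniform, and given $x$ the samples are independent with law
$(1+\eps h_x)P$. For example, let $X=\F_2^n$, let $Z=\F_2^n\times\F_2$ with the uniform
measure, and let $h_x(a,b)=(-1)^{a\cdot x+b}$. Then (\ref{bessel}) is Plancherel's
theorem. The case $\eps=1$ is parity learning, and for $\eps<1$ each equation is wrong
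with probability $(1-\eps)/2$.

A \emph{learner} with $S$ qubits and $T$ steps consists of a state $\rho_0$ on a Hilbert
space $H$ of dimension $D=2^S$, together with quantum channels $\Phi_{t,z}$ on
$\mc{B}(H)$ for $1\leq t\leq T$ and $z\in Z$. On reading the sample $z$ at time $t$, the
learner applies $\Phi_{t,z}$. The channels are arbitrary, so neither the computation nor
the workspace within a step is restricted. Classical memory is counted as part of $S$. We
put
\[
\Phi_t^x=\E_z(1+\eps h_x(z))\Phi_{t,z},\qquad \Phi_t^0=\E_z\Phi_{t,z},\qquad
\rho_t^x=\Phi_t^x\cdots\Phi_1^x(\rho_0).
\]
Thus $\rho_t^x$ is the state of the memory given the secret, while $\Phi_t^0$ describes a
sample drawn from $P$, which carries no information.

A family $(\rho^x)_{x\in X}$ of positive operators is \emph{$(A,\delta)$-flat} if there
are positive operators $\alpha$ and $\Delta^x$ with
\[
\rho^x\leq\alpha+\Delta^x,\qquad \tr\alpha\leq A,\qquad \E_x\tr\Delta^x\leq\delta .
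\]
In this case any measurement $(M^x)_{x\in X}$ finds the secret with probability
\begin{equation}\label{guess}
\E_x\tr(\rho^xM^x)\leq A/|X|+\delta .
\end{equation}
Throughout, we fix a learning problem of order $n\geq24$ and bias $\eps$, and we set
$k=\lfloor n/(3\eps)\rfloor$. Note that
\begin{equation}\label{k}
k\geq n/4+1\geq 7,\qquad k\geq n/(4\eps),\qquad (1+\eps)^k\leq e^{n/3}\leq2^{n/2}.
\end{equation}

\section{The Uncertainty Principle}

For a positive operator $F$ and a positive invertible operator $\Sigma$, let
\[
Q(F,\Sigma)=\tr\big(\Sigma^{-\theta}F\,\Sigma^{-\theta}\big)^k,\qquad
\theta=\frac{k-1}{2k}.
\]
For states, $(k-1)^{-1}\log Q$ is the sandwiched R\'enyi divergence of order $k$. The
quantity $Q$ is increasing in $F$ and additive over direct sums. For $s>0$ it satisfies
\[
Q(sF,\Sigma)=s^kQ(F,\Sigma),\qquad Q(sF,s\Sigma)=sQ(F,\Sigma),\qquad
Q(\Sigma,\Sigma)=\tr\Sigma .
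\]
We need two known trace inequalities. The first is the finite-exponent form of the
Golden--Thompson inequality, which it yields through the Lie product formula.

\begin{lem}\cite{LT,Araki}\label{LT}\textnormal{[Lieb--Thirring Inequality]}
If $A$ and $B$ are positive operators, then $\tr(A^{1/2}BA^{1/2})^k\leq\tr(A^kB^k)$.
\end{lem}

\begin{lem}\cite{FL2,Beigi}\label{DPI}\textnormal{[Data Processing Inequality]}
Let $\Phi$ be a quantum channel, let $F\geq0$, and suppose that $\Sigma$ and
$\Phi(\Sigma)$ are positive and invertible. Then
$Q(\Phi(F),\Phi(\Sigma))\leq Q(F,\Sigma)$.
\end{lem}

The \emph{Fourier transform} of a family of operators $(G^x)_{x\in X}$ is the function
$\hat G(z)=\E_x\,h_x(z)G^x$. Note that $\E_z\hat G(z)=0$. The next lemma provides the
overlap estimate.

\begin{lem}\label{overlap}
Let $\Sigma$ be positive and invertible, and let $0\leq G^x\leq b\Sigma$ for all $x$. Then
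\[
\E_z\,\hat G(z)\Sigma^{-1}\hat G(z)\leq 2^{-n}b^2\,\Sigma .
\]
\end{lem}

\begin{proof}
For a vector $v$, apply (\ref{bessel}) to each coordinate of $\Sigma^{-1/2}G^xv$. This
gives
\[
\E_z\norm{\Sigma^{-1/2}\hat G(z)v}^2\leq2^{-n}\,\E_x\norm{\Sigma^{-1/2}G^xv}^2 .
\]
Since $0\leq\Sigma^{-1/2}G^x\Sigma^{-1/2}\leq b$, we have
$G^x\Sigma^{-1}G^x\leq b^2\Sigma$, and the claim follows.
\end{proof}

\begin{thm}\label{UP}
Let $F\geq\Sigma$ be positive and invertible, and let $0\leq G^x\leq b\Sigma$ for all $x$.
If $-F\leq\hat G(z)\leq F$ for all $z$, then
\begin{equation}\label{inq}
\E_z\,Q\big(F+\eps\hat G(z),\Sigma\big)\leq\big(1+2^{-n/2}b^2\big)\,Q(F,\Sigma).
\end{equation}
\end{thm}

\begin{proof}
Put $L=\Sigma^{-\theta}F\Sigma^{-\theta}$ and
$C_z=L^{-1/2}\Sigma^{-\theta}\hat G(z)\Sigma^{-\theta}L^{-1/2}$. Then $-1\leq C_z\leq1$
and $\E_zC_z=0$. Since $F^{-1}\leq\Sigma^{-1}$ and $\Sigma\leq F$, Lemma \ref{overlap}
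gives
\[
\E_zC_z^2=L^{-1/2}\Sigma^{-\theta}\big(\E_z\,\hat G(z)F^{-1}\hat G(z)\big)
\Sigma^{-\theta}L^{-1/2}\leq2^{-n}b^2 .
\]
By the binomial theorem, $(1+\eps u)^k\leq1+k\eps u+(1+\eps)^ku^2$ for $u\in[-1,1]$.
Lemma \ref{LT} therefore yields
\begin{align*}
\E_z\,Q\big(F+\eps\hat G(z),\Sigma\big)
&=\E_z\tr\big(L^{1/2}(1+\eps C_z)L^{1/2}\big)^k
\leq\E_z\tr\big(L^k(1+\eps C_z)^k\big)\\
&\leq\big(1+(1+\eps)^k\,2^{-n}b^2\big)\tr L^k .
\end{align*}
As $\tr L^k=Q(F,\Sigma)$, the result follows from (\ref{k}).
\end{proof}

\begin{remark}
The hypothesis $G^x\leq b\Sigma$ says that $G$ is not concentrated at any point of $X$.
The conclusion says that its Fourier transform is then negligible at most frequencies, as
measured by a divergence of order $k$. The dimension of the Hilbert space does not appear
in (\ref{inq}).
\end{remark}

The states of a learner satisfy such a hypothesis only up to an error. To handle the error
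we use the following decomposition, a variant of the smoothing argument of Datta and
Renner \cite{DR}.

\begin{lem}\label{split}
Let $\nu,\alpha,\Delta$ be positive operators with $\nu\leq\alpha+\Delta$. Then
$\nu=g+e$, where $0\leq g\leq\alpha$ and $\pm e\leq s\alpha+2s^{-1}\Delta$ for every
$0<s\leq1$.
\end{lem}

\begin{proof}
With inverses taken on the support of $\alpha+\Delta$, let
$\xi=\alpha(\alpha+\Delta)^{-1}\nu^{1/2}$ and $\zeta=\Delta(\alpha+\Delta)^{-1}\nu^{1/2}$.
Then $\xi+\zeta=\nu^{1/2}$ and $\xi\xi^*\leq\alpha(\alpha+\Delta)^{-1}\alpha\leq\alpha$.
Similarly, $\zeta\zeta^*\leq\Delta$. Take $g=\xi\xi^*$ and
$e=\xi\zeta^*+\zeta\xi^*+\zeta\zeta^*$, and use
$\pm(\xi\zeta^*+\zeta\xi^*)\leq s\,\xi\xi^*+s^{-1}\zeta\zeta^*$.
\end{proof}

We can now define our measure of progress. Fix $\Lm\geq1$. A family $f=(f^x)_{x\in X}$ in
$\mc{B}(H)$ is \emph{admissible} if $0\leq f^x\leq\Lm$ and $\E_xf^x\leq1$. For a family
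$\nu=(\nu^x)$ of positive operators on $H$ and a positive invertible $\sigma$ on $H$, put
\[
\Psi(\nu,\sigma)=\sup_{f\text{ admissible}}
Q\big(1\ten\sigma+\E_xf^x\ten\nu^x,\ 1\ten\sigma\big)^{1/k}.
\]
Note that $\Psi(\nu,\sigma)^k\geq D\tr\sigma$.

\begin{cor}\label{step}
Let $0<\gamma\leq1$, $a\geq1$ and $d\geq0$ satisfy
\begin{equation}\label{cond}
8\Lm ad\leq\gamma^2\qquad\text{and}\qquad2^{-n/2}\Lm^2a^2\leq\gamma .
\end{equation}
Suppose that $\tr\sigma\geq1$ and that $\nu^x\leq\alpha+\Delta^x$ for positive operators
with $\alpha\leq a\sigma$ and $\E_x\Delta^x\leq d\sigma$. Let $\eta$ be positive and
invertible with $\tr\eta\leq3\gamma$. Then for any step $t$ of a learner,
\[
\Psi\big((\Phi_t^x(\nu^x))_x,\ \Phi_t^0(\sigma)+\eta\big)\leq(1+\gamma)^2\,\Psi(\nu,\sigma).
\]
\end{cor}

\begin{proof}
Fix an admissible $f$, and put
\[
\Sigma=1\ten\sigma,\qquad F=\Sigma+\E_xf^x\ten\nu^x,\qquad
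B(z)=\E_x\,h_x(z)f^x\ten\nu^x .
\]
Then $\pm B(z)\leq F$. Write $\nu^x=g^x+e^x$ as in Lemma \ref{split}, and let
$G^x=f^x\ten g^x$, so that $0\leq G^x\leq\Lm a\Sigma$. Taking $s=\gamma/(2a)$ and using
admissibility, we get
\[
\pm\big(B(z)-\hat G(z)\big)\leq\E_xf^x\ten(s\alpha+2s^{-1}\Delta^x)
\leq\Big(\frac\gamma2+\frac{4\Lm ad}{\gamma}\Big)\Sigma\leq\gamma F .
\]
Hence $\pm\hat G(z)\leq(1+\gamma)F$ and $F+\eps B(z)\leq(1+\gamma)F+\eps\hat G(z)$.
Theorem \ref{UP}, applied to $(1+\gamma)F$ with $b=\Lm a$, gives
\[
\E_z\,Q(F+\eps B(z),\Sigma)\leq(1+\gamma)^{k+1}Q(F,\Sigma).
\]

Next, consider the pair of operators
\[
\Big(\bigoplus_zP(z)\big(F+\eps B(z)\big)\Big)\oplus(1\ten\eta),\qquad
\Big(\bigoplus_zP(z)\Sigma\Big)\oplus(1\ten\eta).
\]
Take the channel which applies $\mathrm{id}\ten\Phi_{t,z}$ to the summand $z$, applies the
identity to the last summand, and adds the results. With $\sigma'=\Phi_t^0(\sigma)+\eta$,
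it sends this pair to $1\ten\sigma'+\E_xf^x\ten\Phi_t^x(\nu^x)$ and $1\ten\sigma'$. By
Lemma \ref{DPI}, the value of $Q$ on the latter pair is at most
\[
(1+\gamma)^{k+1}Q(F,\Sigma)+D\tr\eta
\leq\big((1+\gamma)^{k+1}+3\gamma\big)\Psi(\nu,\sigma)^k
\leq(1+\gamma)^{2k}\Psi(\nu,\sigma)^k .
\]
Taking the supremum over $f$ completes the proof.
\end{proof}

\section{Bounded Memory and Truncation}

The size of the memory enters when we pass from $\Psi$ to the outcome of a measurement.
The next lemma plays the role that the Gibbs variational principle has in \cite{FL,CK}.
The dimension appears in it only through its $k$th root.

\begin{lem}\label{var}
Suppose that $\tr\sigma\geq1$. If $0\leq Y^x\leq1$ for all $x$, then
\[
\E_x\tr(\nu^xY^x)\leq(2D\Lm)^{1/k}\,\Psi(\nu,\sigma)
\Big(\frac{\tr\sigma}{\Lm}+\E_x\tr(\sigma Y^x)\Big).
\]
\end{lem}

\begin{proof}
Fix an orthonormal basis $(e_i)$ of $H$ and let $\Omega=\sum_ie_i\ten e_i$. Then
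$\la(A^{\mathsf t}\ten B)\Omega,\Omega\ra=\tr(AB)$, where $\mathsf t$ denotes the
transpose. Put
\[
\om=1+\Lm\,\E_xY^x,\qquad f^x=\Lm\big(\om^{-1/2}Y^x\om^{-1/2}\big)^{\mathsf t},\qquad
w=\big((\om^{1/2})^{\mathsf t}\ten1\big)\Omega .
\]
The family $f$ is admissible. Let $F=1\ten\sigma+\E_xf^x\ten\nu^x$. The operator norm is
dominated by the Schatten $k$-norm, so $F\leq\Psi(\nu,\sigma)\,(1\ten\sigma^{1-1/k})$.
Hence
\[
\Lm\,\E_x\tr(\nu^xY^x)\leq\la Fw,w\ra\leq\Psi(\nu,\sigma)\tr(\om\sigma^{1-1/k})
\leq\Psi(\nu,\sigma)\,\big(\tr(\om\sigma)\big)^{1-1/k}(\tr\om)^{1/k},
\]
where the last step is H\"older's inequality in an eigenbasis of $\sigma$. It remains to
note that $\tr\om\leq2D\Lm$ and
$\tr(\om\sigma)=\tr\sigma+\Lm\,\E_x\tr(\sigma Y^x)\geq1$.
\end{proof}

We next remove the part of $\nu^x$ which is large compared to $\sigma$. The construction
uses pinching, a standard device in quantum hypothesis testing (cf.\ \cite{Hay}).

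\begin{lem}\label{trunc}
Suppose that the spectrum of $\sigma$ meets at most $K$ of the intervals
$(2^{-j},2^{-j+1}]$, $j\in\mathbb Z$, and let $\lm>0$. For any family $\nu$ of positive
operators there are projections $\Pi^x$ such that the family $\nu'^x=\Pi^x\nu^x\Pi^x$ and
the projections $Y^x=1-\Pi^x$ satisfy
\[
\nu'^x\leq\lm\sigma,\qquad\Psi(\nu',\sigma)\leq K\,\Psi(\nu,\sigma),\qquad
\tr(\sigma Y^x)\leq\frac{2K}{\lm}\tr(\nu^xY^x).
\]
\end{lem}

\begin{proof}
Let $P_j$ be the spectral projection of $\sigma$ for $(2^{-j},2^{-j+1}]$. Put
$\tilde\sigma=\sum_j2^{-j}P_j$, so that $\tilde\sigma\leq\sigma\leq2\tilde\sigma$. The
channel $\mc P(A)=\sum_jP_jAP_j$ fixes $\sigma$. By the Cauchy--Schwarz inequality,
$A\leq K\mc P(A)$ for all $A\geq0$.

Let $\Pi^x$ be the spectral projection of $\mc P(\nu^x)-(\lm/K)\tilde\sigma$ for
$(-\infty,0]$. It commutes with each $P_j$, hence with $\tilde\sigma$, and hence with
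$\mc P(\nu^x)$. Therefore $\nu'^x\leq K\,\Pi^x\mc P(\nu^x)\Pi^x$, and the right side is
dominated both by $\lm\tilde\sigma$ and by $K\mc P(\nu^x)$. The first bound gives
$\nu'^x\leq\lm\sigma$. The second gives, for admissible $f$,
\[
1\ten\sigma+\E_xf^x\ten\nu'^x\leq
K\,(\mathrm{id}\ten\mc P)\big(1\ten\sigma+\E_xf^x\ten\nu^x\big),
\]
so that $\Psi(\nu',\sigma)\leq K\Psi(\nu,\sigma)$ by Lemma \ref{DPI}. Finally,
\[
\tr(\nu^xY^x)=\tr\big(\mc P(\nu^x)Y^x\big)\geq\frac\lm K\tr(\tilde\sigma Y^x)
\geq\frac{\lm}{2K}\tr(\sigma Y^x).\qedhere
\]
\end{proof}

Because of the factor $K$, we cannot truncate after every sample. Instead we cut time into
$m$ blocks and truncate only at their ends. Inside a block, we use the result we are
proving for the shorter time scale.

Fix integers $T\geq2$ and $m\geq2$, and put
\begin{equation}\label{param}
K=S+\log T+5,\qquad\lm=32\,D^{2/k}K^m,\qquad R=T\lm .
\end{equation}
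Say that $\mathsf P(T_0,\delta)$ holds if, for every learner with $S$ qubits and at most
$\min(T_0,T)$ steps, the family of final states is $(\lm^2,\delta)$-flat. The point of the
following proposition is that the first flatness parameter does not grow.

\begin{prop}\label{ind}
Let $T_0\geq1$ be an integer and let $\delta\geq2^{-n/4}$. Then $\mathsf P(T_0,\delta)$
implies $\mathsf P(mT_0,R^8\delta)$.
\end{prop}

\begin{proof}
Every family of states is $(0,1)$-flat, so we may assume that $R^8\delta<1$. Put
\[
\Lm=\frac1{R^6\delta},\qquad\gamma=\frac1{6T},\qquad a=\frac{2\lm^3}{\gamma},\qquad
d=\frac{2\lm\delta}{\gamma}.
\]
Then $1\leq\Lm\leq2^{n/4}R^{-6}$. Since $\lm\geq32\cdot6^2$, we have
\[
8\Lm ad=\frac{1152}{T^4\lm^2}\leq\gamma^2,\qquad
2^{-n/2}\Lm^2a^2\leq\frac{144}{T^{10}\lm^6}\leq\gamma ,
\]
so (\ref{cond}) holds. Consider a learner with $T'$ steps, where
$1\leq T'\leq\min(mT_0,T)$. Call $t$ a \emph{checkpoint} if $t=T'$ or if $t$ is a positive
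multiple of $T_0$ less than $T'$. There are at most $m$ checkpoints.

\smallskip
\emph{The truncated process.} We construct families $\nu_t$ and operators $\sigma_t$, for
$0\leq t\leq T'$, such that
\begin{equation}\label{sigma}
\sigma_t\geq\frac\gamma D\,1,\qquad1\leq\tr\sigma_t\leq1+\gamma+3\gamma t\leq2,
\end{equation}
and such that, for some positive operators $\alpha_t$ and $\Delta_t^x$,
\begin{equation}\label{flat}
\nu_t^x\leq\alpha_t+\Delta_t^x,\qquad\alpha_t\leq a\sigma_t,\qquad
\E_x\Delta_t^x\leq d\sigma_t .
\end{equation}
When $t$ is $0$ or a checkpoint we will have $\nu_t^x\leq\lm\sigma_t$, which gives
(\ref{flat}) with $\Delta_t^x=0$.

Start with $\nu_0^x=\rho_0$ and $\sigma_0=\rho_0+(\gamma/D)1$. For $t\geq1$ put
\[
\tilde\nu_t^x=\Phi_t^x(\nu_{t-1}^x),\qquad\sigma_t=\Phi_t^0(\sigma_{t-1})+\eta_t,
\]
where $\eta_t$ and $\nu_t$ are chosen as follows.

Suppose that $t$ is not a checkpoint. We set $\nu_t=\tilde\nu_t$. Let $s$ be the last
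checkpoint before $t$, or $0$ if there is none. Then $t-s<T_0$ and
$\nu_t^x\leq\lm\,\Phi_t^x\cdots\Phi_{s+1}^x(\sigma_s)$. Apply $\mathsf P(T_0,\delta)$ to
the learner which starts in the state $\sigma_s/\tr\sigma_s$ and performs the steps
$s+1,\dots,t$. We obtain
\[
\nu_t^x\leq\alpha_t+\Delta_t^x,\qquad\tr\alpha_t\leq2\lm^3,\qquad
\E_x\tr\Delta_t^x\leq2\lm\delta .
\]
We then let
\[
\eta_t=\gamma\Big(\frac1D\,1+\frac{\alpha_t}{2\lm^3}
+\frac{\E_x\Delta_t^x}{2\lm\delta}\Big).
\]
This operator has trace at most $3\gamma$, so (\ref{sigma}) holds, and (\ref{flat})
follows from $\eta_t\leq\sigma_t$.

Suppose that $t$ is a checkpoint. We set $\eta_t=(\gamma/D)1$, so (\ref{sigma}) holds. The
spectrum of $\sigma_t$ lies in $[1/(6TD),2]$, and thus meets at most $K$ dyadic intervals.
Apply Lemma \ref{trunc} to $\tilde\nu_t$ and $\sigma_t$, and let
$\nu_t^x=\Pi_t^x\tilde\nu_t^x\Pi_t^x$ and $Y_t^x=1-\Pi_t^x$. Then
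$\nu_t^x\leq\lm\sigma_t$, as required.

\smallskip
\emph{The discarded mass.} Since $\nu_0^x\leq\sigma_0$, we have
$\Psi(\nu_0,\sigma_0)\leq2(2D)^{1/k}$. By (\ref{sigma}), (\ref{flat}) and Corollary
\ref{step},
\[
\Psi(\tilde\nu_t,\sigma_t)\leq(1+\gamma)^2\,\Psi(\nu_{t-1},\sigma_{t-1})
\qquad(1\leq t\leq T').
\]
Each truncation multiplies $\Psi$ by at most $K$, and $(1+\gamma)^{2T}\leq e^{1/3}$. Thus,
at every checkpoint $t$,
\[
\Psi(\tilde\nu_t,\sigma_t)\leq2(2D)^{1/k}e^{1/3}K^{m-1}\leq4D^{1/k}K^{m-1}.
\]
Let $p_t=\E_x\tr(\tilde\nu_t^xY_t^x)$. We have $(2\Lm)^{1/k}\leq2$ by (\ref{k}), and
$8D^{2/k}K^{m-1}=\lm/(4K)$. Lemma \ref{var} and the last assertion of Lemma \ref{trunc}
now give
\[
p_t\leq\frac{\lm}{4K}\Big(\frac2\Lm+\frac{2K}{\lm}\,p_t\Big)
=\frac{\lm}{2K\Lm}+\frac{p_t}2 .
\]
Hence $p_t\leq\lm/\Lm$.

\smallskip
\emph{Comparison with the learner.} At a checkpoint we have
$\tilde\nu_t^x\leq2\nu_t^x+2Y_t^x\tilde\nu_t^xY_t^x$. Channels preserve the operator
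order, so
\[
\rho_{T'}^x\leq2^m\nu_{T'}^x
+2^m\sum_{t\text{ checkpoint}}\Phi_{T'}^x\cdots\Phi_{t+1}^x
\big(Y_t^x\tilde\nu_t^xY_t^x\big).
\]
The first term is dominated by $2^m\lm\sigma_{T'}$, which does not depend on $x$ and has
trace at most $2^{m+1}\lm\leq\lm^2$. The second has average trace at most
$m2^m\lm/\Lm\leq\lm^2R^6\delta\leq R^8\delta$. Thus the final family is
$(\lm^2,R^8\delta)$-flat.
\end{proof}

\begin{thm}\label{theorem}
Let $T,m\geq2$ be integers, let $\lm$ and $R$ be as in \textnormal{(\ref{param})}, and let
$\ell=\lceil\log T/\log m\rceil$. For every learner with $S$ qubits and $T$ steps, and
every $t\leq T$, the family $(\rho_t^x)_{x\in X}$ is
$\big(\lm^2,\,R^{8\ell}\,2^{-n/4}\big)$-flat.
\end{thm}

\begin{proof}
Since $\rho_0^x=\rho_0$ and $\rho_1^x\leq2\Phi_1^0(\rho_0)$, the property
$\mathsf P(1,2^{-n/4})$ holds. Apply Proposition \ref{ind} $\ell$ times, and note that
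$m^\ell\geq T$.
\end{proof}

\section{Special Cases and Cryptography}

We first choose the parameter $m$.

\begin{cor}\label{explicit}
There are absolute constants $c>0$ and $n_0$ with the following property. Let $n\geq n_0$,
$1/n\leq\eps\leq1$ and $1\leq r\leq c\sqrt{n/\log n}$, and suppose that
\begin{equation}\label{range}
S\leq\frac{cn^2}{\eps r}\qquad\text{and}\qquad T\leq n^r .
\end{equation}
Then $T\leq2^{n/800}$, and $(\rho_t^x)_{x\in X}$ is $(2^{n/400},2^{-n/5})$-flat for every
$t\leq T$.
\end{cor}

\begin{proof}
We may assume that $T\geq2$. Take $c=1/8000$ and $m=\lceil n^{1/4}\rceil$. Then
$\ell\leq4r+1\leq5r$ and $K\leq n^4$. By (\ref{k}) we also have $2S/k\leq8cn/r$. Hence,
for large $n$,
\[
r\log R\leq r\Big(r\log n+5+\frac{8cn}r+8n^{1/4}\log n\Big)
\leq c^2n+8cn+O(n^{3/4}\log n)\leq10cn .
\]
It follows that $T,\lm\leq R\leq2^{n/800}$ and that
$R^{8\ell}\leq2^{400cn}=2^{n/20}$. Now apply Theorem \ref{theorem}.
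\end{proof}

Combining this with (\ref{guess}), and increasing $n_0$ if necessary, we obtain the main
result.

\begin{cor}\label{parity}
Under the hypotheses of Corollary \ref{explicit}, a learner for $n$-bit parity with bias
$\eps$ finds the secret with probability at most $2^{-n/6}$. In particular, learning
parity from polynomially many exact equations requires $\Omega(n^2)$ qubits of memory.
\end{cor}

For $\eps=1$ this gives (\ref{main}). For $1/n\leq\eps<1$ and polynomially many samples,
the bound is $\Omega(n^2/\eps)$, the same amount of memory as in the classical theorem of
\cite{GKLR}.

\begin{remark}
Let $M$ be a matrix with entries $\pm1$, with rows indexed by a set $I$ and columns by $X$.
Suppose that the samples are $(i,M_{ix})$, with $i$ uniform in $I$. Taking
$Z=I\times\{\pm1\}$ and $h_x(i,b)=bM_{ix}$, we see that (\ref{bessel}) holds with
$2^{-n}=\norm{M}^2/(|I||X|)$, where $\norm{M}$ is the operator norm. Since
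$\norm{M}^2\geq|I|$, we have $|X|\geq2^n$. Thus Corollary \ref{parity} holds for this
problem as well. This is the spectral hypothesis considered classically in \cite{Raz2}.
\end{remark}

Under the same hypotheses, the learner cannot even detect that the samples depend on a
secret. Let $\rho_T^0=\Phi_T^0\cdots\Phi_1^0(\rho_0)$ be the final state when all samples
are drawn from $P$.

\begin{cor}\label{dist}
Under the hypotheses of Corollary \ref{explicit}, with $n_0$ sufficiently large,
\[
\norm{\E_x\rho_T^x-\rho_T^0}_1\leq2^{-n/11}.
\]
\end{cor}

\begin{proof}
Let $A=2^{n/400}$ and $\delta=2^{-n/5}$. For $0\leq t<T$ we have
\[
\E_x\rho_{t+1}^x-\Phi_{t+1}^0(\E_x\rho_t^x)
=\eps\,\E_z\Phi_{t+1,z}\big(\E_xh_x(z)\rho_t^x\big).
\]
Channels contract the trace norm, so the quantity to be estimated is at most
$\sum_{t<T}\E_z\norm{\E_xh_x(z)\rho_t^x}_1$.

Fix $t$, and let $\rho_t^x\leq\alpha+\Delta^x$ be given by Corollary \ref{explicit}. Write
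$\rho_t^x=g^x+e^x$ as in Lemma \ref{split}. Taking $s=\sqrt{\delta/A}$ gives
$\E_x\norm{e^x}_1\leq3\sqrt{A\delta}$. By the Cauchy--Schwarz inequality and Lemma
\ref{overlap}, applied on the support of $\alpha$,
\[
\E_z\norm{\hat g(z)}_1\leq(\tr\alpha)^{1/2}
\big(\E_z\tr(\hat g(z)\alpha^{-1}\hat g(z))\big)^{1/2}\leq2^{-n/2}A .
\]
The sum is therefore at most $T\big(2^{-n/2}A+3\sqrt{A\delta}\,\big)$. Since
$T\leq2^{n/800}$, this is less than $2^{-n/11}$ for large $n$.
\end{proof}

Raz \cite{Raz1} proposed the following encryption scheme. The key is a uniform
$x\in\F_2^n$, and a bit $u$ is sent as $(a,\,a\cdot x+u)$ with a fresh uniform $a$. The
honest parties need only $O(n)$ bits of classical memory. For a fixed message, an
eavesdropper is a parity learner, because the message bits can be absorbed into the
channels $\Phi_{t,z}$. The state $\rho_T^0$ of this learner does not depend on the message.
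Corollary \ref{dist} therefore has the following consequence.

\begin{cor}
Let $n\geq n_0$ and $1\leq r\leq c\sqrt{n/\log n}$. Suppose that an eavesdropper with at
most $cn^2/r$ qubits of memory observes the encryption of one of two given messages of the
same length, at most $n^r$. Then the two possible final states of the memory differ by at
most $2^{1-n/11}$ in trace norm.
\end{cor}

It remains open whether (\ref{raz}) holds in full for quantum memory. Theorem \ref{UP} is
not the obstacle, since its loss per sample is exponentially small. The limit on the number
of samples comes from the factor $K$ in Lemma \ref{trunc}, which reflects coherence between
the spectral subspaces of $\sigma$. It would be interesting to know whether there is a
truncation which increases $\Psi$ only by a factor $1+2^{-\Omega(n)}$.

\end{document}
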